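# Harmonic functions of polynomial growth need not exist under nonnegative Ricci curvature and Euclidean volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a complete manifold with nonnegative Ricci curvature and Euclidean volume growth on which every harmonic function of polynomial growth is constant. More generally, we prescribe the entire sequence of growth degrees subject to a majorization condition, and we prove that this condition is asymptotically necessary. As consequences, we disprove the Colding–Minicozzi frequency conjecture and determine the sharp constants in their asymptotic dimension bounds for harmonic and ancient caloric functions.

## 1. Introduction

Let $M^n$ be complete with $\mathrm{Ric}\ge0$, where $n\ge3$, and put $m=n-1$. Suppose that the asymptotic volume ratio
$$v=\lim_{R\to\infty}\frac{\mathrm{Vol}\,B_R}{\omega_nR^n}$$
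is positive. Let $\mathcal H_d(M)$ and $\mathcal P_d(M)$ be the spaces of harmonic and of ancient caloric functions of polynomial growth at most $d$, as in [CM4]. Define
$$\deg u=\limsup_{R\to\infty}\frac{\log\sup_{B_R}|u|}{\log R},\qquad d_j(M)=\inf\{d:\dim\mathcal H_d(M)\ge j+1\}\quad(j\ge1),$$
with $\inf\emptyset=\infty$. On a cone of volume ratio $v$, Weyl's law gives $d_j\sim w_j$, where
$$w_j=\Big(\frac{m!\,j}{2v}\Big)^{1/m}.$$

### Previous results

*Upper bounds.* Colding and Minicozzi proved Yau's conjecture that $\mathcal H_d$ is finite dimensional [CM1], and then the bound $\dim\mathcal H_d\le C_nv\,d^{n-1}+o(d^{n-1})$ [CM3]. In [CM4] they proved
$$\dim\mathcal P_{2k}(M)\le\sum_{i=0}^k\dim\mathcal H_{2i}(M),\tag{1.1}$$
and deduced $\dim\mathcal P_d\le C_nv\,d^n+o(d^n)$.

*Existence.* When $v=0$, all harmonic functions of polynomial growth may be constant [So]. When $v>0$ and the tangent cone at infinity is unique, nonconstant ones exist (Ding [Di], Xu [Xu]), and Huang [Hu] proved that $d_j(M)\sim w_j$. Whether $v>0$ alone gives even one nonconstant function has been open [Xu, Question 1.3].

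*Frequency.* Colding and Minicozzi [CM2] conjectured that, when $v>0$, every harmonic function of polynomial growth has bounded frequency. Xu [Xu] proved this when the tangent cone is unique.

*Euclidean comparison.* Yau's proposed inequality $\dim\mathcal H_k(M)\le\dim\mathcal H_k(\mathbb R^n)$ for integers $k$ was recently disproved by OpenAI, in some even dimension [O1] and in dimension three [O2]. In [O2] the ratio of the two sides exceeds any given $c<9v/4$ for large $k$, but the metric is chosen after $k$. That paper asserts neither optimality nor an asymptotic statement for a fixed manifold.

### New results

Call a smooth metric on $\mathbb R^n$ a *$v$-metric* if it has $\mathrm{Ric}\ge0$ and asymptotic volume ratio $v$, is bi-Lipschitz to the Euclidean metric, and has $|\mathrm{Rm}|=O(r^{-2})$.

**Theorem 1.** For every $n\ge3$ and $0<v<1/2$ there is a $v$-metric on $\mathbb R^n$ for which every harmonic function of polynomial growth is constant.

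This is the case $l=1$, $d_j\equiv\infty$ of the next theorem.

**Theorem 2.** Let $n\ge3$ and $l\ge1$ be integers, and let $0<v<l/(l+1)$. Put $k_0=\dim\mathcal H_{l-1}(\mathbb R^n)$, so that $k_0=1$ when $l=1$. There is a sequence $0<\alpha_1<\alpha_2<\cdots$ with $\alpha_j\sim w_j$ that has the following property.

Let $d_1\le d_2\le\cdots$ be any sequence in $(0,\infty]$ with $d_j=\alpha_j$ for $j<k_0$ and
$$\sum_{j\le k}d_j\ge\sum_{j\le k}\alpha_j\qquad\text{for all }k.\tag{1.2}$$
Then some $v$-metric satisfies $d_j(M)=d_j$ for all $j$. For each $j\ge k_0$ it carries a harmonic function of degree $d_j$ with unbounded frequency. If $l=1$, every nonconstant harmonic function on it has unbounded frequency.

Condition (1.2) is asymptotically necessary on every manifold.

**Theorem 3.** If $M^n$ is complete with $\mathrm{Ric}\ge0$ and $v>0$, then
$$\sum_{j\le k}d_j(M)\ge(1-o(1))\sum_{j\le k}w_j\qquad(k\to\infty).$$

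**Corollary 4.** Let $n\ge3$.

(a) The frequency conjecture fails for every $v\in(0,1)$.

(b) Every $M$ as in Theorem 3 satisfies
$$\limsup_{d\to\infty}\frac{\dim\mathcal H_d(M)}{\dim\mathcal H_d(\mathbb R^n)}\le\Big(\frac n{n-1}\Big)^{n-1}v.$$
For every $v\in(0,1)$, equality holds along the integers for a $v$-metric whose lower limit is $0$. Also, every number in $[0,v]$ is the limit of this ratio for some $v$-metric.

(c) Every $M$ as in Theorem 3 satisfies
$$\limsup_{d\to\infty}\frac{\dim\mathcal P_d(M)}{\dim\mathcal P_d(\mathbb R^n)}\le v,$$
with equality on $\mathbb R^n$.

Thus in each dimension $n\ge3$ a single metric violates Yau's comparison at infinitely many integers. In contrast, the caloric comparison holds for all large degrees on each fixed manifold.

Some restriction on $v$ is needed in Theorem 1. For $v$ near $1$, the links of all tangent cones are nearly round and share a spectral gap, so Xu's existence argument applies. We do not prove that the threshold $1/2$ is optimal.

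### Method and credit

Our metrics are cones whose links vary slowly with a fixed volume form, as in Colding–Naber [CN]. Steering harmonic functions through eigenvalue crossings to average their growth rates, with all crossings tuned by a fixed point argument, is the method of [O2]. That paper treats a fixed finite set of modes on $S^2$. It contains the $S^2$ versions of Proposition 2.3(a), which goes back to [Uh], and of the nodal argument in Lemma 2.1(b).

We need three further ingredients:

- In every dimension we produce a conical crossing at every index $k\ge k_0$.
- We control unboundedly many modes on one manifold. The tuning uses the classical Herzberg–Longuet-Higgins (Berry) sign change around a conical crossing.
- We prove that the functions constructed account for *all* harmonic functions of polynomial growth. This is what gives nonexistence.

## 2. Eigenvalue crossings

Let $h_\circ$ be the unit round metric on $S=S^m$, with volume form $\mu$. Let $\mathcal M$ be the space of smooth metrics with volume form $\mu$. Writing $h=h_\circ(e^Z\cdot,\cdot)$ identifies $\mathcal M$ with the Fréchet space of traceless symmetric fields $Z$. The tangent vectors at $h$ are the $h$-traceless symmetric tensors $\dot h$.

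Let $\mathcal E\subset L^2(\mu)$ be the real functions of mean zero. The eigenvalues of $-\Delta_h$ on $\mathcal E$ are $0<\lambda_1(h)\le\lambda_2(h)\le\cdots$. We say that *gap $k$ is open* if $\lambda_k<\lambda_{k+1}$, and *closed* otherwise. When it is open, $E_k(h)$ denotes the span of the first $k$ eigenfunctions and $\Pi_k$ the orthogonal projection onto it. Put $E_0=0$.

We use standard perturbation theory [Ka]. In a smooth finite-dimensional family $h(z)$, the eigenvalues issuing from an eigenspace $E$ of $h(0)$ are those of a smooth family $R(z)$ of quadratic forms on $E$. The form $R(0)$ is scalar, and its derivative in the direction $\dot h$ is
$$Q_{\dot h}(\phi)=-\int\dot h(\nabla\phi,\nabla\phi)\,d\mu.$$
The same reduction applies to perturbations of a symmetric matrix, where the derivative is the restriction of the perturbation to the eigenspace.

For a subspace $E$ of an eigenspace, let $\mathcal Q(E)$ be the vector space of all forms $Q_{\dot h}|_E$. Let $\xi,\eta\in E^*$ be differentiation along two orthonormal vectors at one point of $S$. Concentrating $\dot h$ at that point shows that
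$$\xi\eta,\quad\xi^2-\eta^2\ \in\ \mathcal Q(E).\tag{2.1}$$

**Lemma 2.1.** Let $P$ be a 2-plane in an eigenspace of $h$ with eigenvalue $\lambda$.

(a) The functionals $\xi,\eta$ can be chosen independent on $P$. Consequently $\mathcal Q(P)$ maps onto the quadratic forms on $P$ modulo scalars.

(b) If $P'$ is a 2-plane in an eigenspace with eigenvalue $\lambda'\ne\lambda$, then some $Q_{\dot h}$ is scalar on $P$ and nonscalar on $P'$.

*Proof.* (a) Let $\phi,\psi$ span $P$. If $d\phi\wedge d\psi\equiv0$, then $\phi\,d\psi-\psi\,d\phi$ is closed and coclosed. It vanishes, because $b_1(S)=0$. So $\psi/\phi$ is constant on an open set, contradicting unique continuation. This proves the first claim. Every nonzero combination of the forms (2.1) is then indefinite on $P$, which proves the second.

(b) Take an orthonormal basis $\phi_1,\phi_2$ of $P$. For a traceless symmetric $2\times2$ matrix $c$, put
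$$q_c=\sum c_{ab}\phi_a\phi_b,\qquad B_c=\sum c_{ab}\,d\phi_a\otimes d\phi_b.$$
Then
$$\int q_c=0,\qquad\operatorname{tr}B_c=\tfrac12\Delta q_c+\lambda q_c,\qquad\operatorname{div}B_c=\tfrac14\,d\Delta q_c.$$
Define $q'_{c'}$ and $B'_{c'}$ in the same way for $P'$.

If (b) fails, the two surjections given by (a) have the same kernel in the space of all $\dot h$. Hence there is a linear isomorphism $c\mapsto c'$ such that $B_c-B'_{c'}=\sigma h$ for some function $\sigma$. Taking the divergence and the trace gives
$$\sigma=\tfrac14\Delta(q_c-q'_{c'}),\qquad(m-2)\sigma=\lambda q_c-\lambda'q'_{c'}.$$
Each of $B_c$ and $B'_{c'}$ is a symmetric product of two 1-forms. If $m\ge3$, they therefore have a common nonzero null vector at each point, so $\sigma=0$. Thus $\lambda q_c=\lambda'q'_{c'}$ for every $m\ge2$.

It follows that there are orthonormal bases $\phi,\psi$ of $P$ and $\phi',\psi'$ of $P'$ with
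$$\phi'\psi'=c_0\phi\psi,\qquad\phi'^2-\psi'^2=c_1(\phi^2-\psi^2)+c_2\phi\psi,\qquad c_0c_1\ne0.$$
Interchanging $\phi$ and $\psi$ if necessary, assume $c_1>0$. These identities show that $\phi$ and $\phi'$ have the same zero set. Then $\lambda$ and $\lambda'$ both equal the first Dirichlet eigenvalue of a common nodal domain, a contradiction. ∎

**Lemma 2.2.** If gap $k$ is closed at $h$, then arbitrarily near $h$ there are metrics for which $\lambda_k=\lambda_{k+1}$ has multiplicity exactly two.

*Proof.* Call a form *$j$-double* if its $j$-th and $(j+1)$-st eigenvalues agree and have multiplicity exactly two. Such forms make up a submanifold of codimension two. Its normal space consists of the forms on the double eigenplane modulo scalars.

We first note a lifting principle. Suppose that $R(z)$ is a smooth family of forms on $E$, that $R(0)$ is scalar, and that $dR_0$ has image $\mathcal Q(E)$. *If $dR_0(z_0)$ is $j$-double, then $R(z)$ is $j$-double for some arbitrarily small $z$.* Indeed, $(R(\epsilon z)-R(0))/\epsilon$ converges to $dR_0(z)$ in $C^1$ near $z_0$. By Lemma 2.1(a), $dR_0$ is transverse to the submanifold at $z_0$.

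It therefore suffices to prove the following claim. *If $E$ is a $q$-dimensional subspace of an eigenspace and $1\le j<q$, then $\mathcal Q(E)$ contains a $j$-double form.*

We use induction on $q$. For $q=2$ take the zero form. For $q\ge3$ it is enough to find a nonscalar $Q_0\in\mathcal Q(E)$ whose $j$-th and $(j+1)$-st eigenvalues agree. The corresponding eigenspace has dimension less than $q$. We then apply the induction hypothesis to it, and the lifting principle to the family $Q_0+Q$, $Q\in\mathcal Q(E)$.

Take independent $\xi,\eta$ as in (2.1). If $1<j<q-1$, then $Q_0=\xi\eta$ works. The case $j=q-1$ follows from the case $j=1$ by changing sign.

Suppose no $Q_0$ exists for $j=1$. Let $V$ be $\mathcal Q(E)$ modulo scalars. The lowest eigenline then defines a line bundle over $V\setminus\{0\}$. This bundle is nonorientable along the loop $\operatorname{Re}(e^{\mathrm i\vartheta}(\xi+\mathrm i\eta)^2)$, $0\le\vartheta\le2\pi$, because the negative cone makes a half turn. Hence $V\setminus\{0\}$ is not simply connected. So $\dim V=2$, and $V$ is spanned by the forms (2.1).

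A nonzero vector in $\ker\xi\cap\ker\eta$ is then an eigenvector of every form in $\mathcal Q(E)$. This contradicts Lemma 2.1(a) for a plane containing that vector. ∎

**Proposition 2.3.** Let $\mathcal U\subset\mathcal M$ be open and connected. Let $\mathcal U_N\subset\mathcal U$ be the set where gaps $1,\dots,N$ are open.

(a) $\mathcal U_N$ is open, dense and connected.

(b) Let $h_*\in\mathcal U_N$, and suppose that gap $k<N$ is closed somewhere in $\mathcal U$. Then there is a smooth family of loops $H^\theta:[0,1]\to\mathcal U$, $0\le\theta\le1$, based at $h_*$, such that:

- all gaps in $\{1,\dots,N\}\setminus\{k\}$ are open along every loop;
- $H^0$ is constant;
- along $H^1$, gap $k$ is open and the bundle $E_k$ is nonorientable.

*Proof.* (a) Openness is clear. Let $Z_s$ be a smooth path in $\mathcal U$. The pairs $(s,P)$, where $P$ is a 2-plane in an eigenspace with eigenvalue at most $\lambda_N(Z_s)$, form a compact set. So a single finite-dimensional space $F$ of variations gives the surjectivity of Lemma 2.1(a) for all of them. The same is true for the metrics $Z_s+z$ with $z\in F$ small.

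Fix $p\le N$ and $q>p$. Consider the set of $(s,z)$ where $\lambda_p=\dots=\lambda_q$ is a complete cluster. Locally it lies in a submanifold of codimension two, defined by requiring $R$ to be scalar on a fixed 2-plane. Countably many such submanifolds cover all these sets, and their projections to $F$ have measure zero.

Thus the whole path $Z_s+z$ lies in $\mathcal U_N$ for almost every small $z$. This gives density and connectedness.

(b) By Lemma 2.2, choose $h\in\mathcal U$ where $\lambda_k=\lambda_{k+1}$ is exactly double, with eigenplane $P$. Choose $N'\ge N$ such that gap $N'$ is open at $h$.

Suppose another eigenvalue of index at most $N'$ is multiple. Lemma 2.1(b) gives a direction that is scalar on $P$ and splits this other eigenvalue. Add two directions given by Lemma 2.1(a) for $P$. The implicit function theorem then gives a curve, tangent to the first direction, along which $\lambda_k=\lambda_{k+1}$. Moving slightly along it opens another gap. After finitely many steps, $k$ is the only closed gap among $1,\dots,N'$.

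By Lemma 2.1(a), there is now a small two-dimensional disc of metrics centred at $h$ on which the traceless part of $R$ is a coordinate. Its boundary lies in $\mathcal U_N$, and the $k$-th eigenline is nonorientable along the boundary. The bundle $E_{k-1}$ extends over the disc, so $E_k$ is nonorientable along the boundary too.

Join the boundary to $h_*$ by a path in $\mathcal U_N$. This gives the loop $H^1$. Contract it within the union of the path and the disc. ∎

## 3. Closing gaps under a Ricci bound

**Proposition 3.1.** Let $b>0$ with $b^m<l/(l+1)$. There is a connected open set $\mathcal U\subset\mathcal M$, containing $h_\circ$ and bounded in $C^2$, such that $\mathrm{Ric}_h>(m-1)b^2h$ on $\mathcal U$ and every gap $k\ge k_0$ is closed somewhere in $\mathcal U$.

*Proof.* The gaps $k\ge k_0$ that are open at $h_\circ$ are those with $k=\dim\mathcal H_p(\mathbb R^n)-1$ for some $p\ge l$. We close them by deforming towards a sphere with a cone angle.

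Fix $\beta$ with $(l+1)/l<\beta<b^{-m}$. On $S$ write $x_1+\mathrm ix_2=ye^{\mathrm i\vartheta}$, where $y=\sin\rho$. For small $\epsilon>0$ consider the path of smooth metrics
$$d\rho^2+\omega^2y^2d\vartheta^2+\cos^2\!\rho\;g_{S^{m-2}},\qquad\omega=(1+\tau y^2)^{-\epsilon},\qquad0\le\tau\le\beta^{1/\epsilon}-1.$$
The last term of the metric is absent when $m=2$. The volume form is $\omega\mu$, and $1/\beta\le\omega\le1$.

Put $F(y)=y\omega$ and $\kappa=yF'/F$. Then $\kappa\in[1-2\epsilon,1]$ is nonincreasing in $y$, so
$$y^2F''/F=\kappa(\kappa-1)+y\kappa'\le0.$$
The eigenvalues of the curvature operator are among $\kappa-(F''/F)\cos^2\rho$, $\kappa$ and $1$. They are therefore at least $1-2\epsilon$.

Rescale each metric to have the volume of $h_\circ$. For small $\epsilon$ its Ricci curvature is then at least
$$(m-1)(1-2\epsilon)\beta^{-2/m}>(m-1)b^2.$$
By Moser's theorem [Mo], pulling back by diffeomorphisms gives a path in $\mathcal M$ starting at $h_\circ$. Neither operation affects which gaps are open, so we argue with the original path.

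Suppose that gap $k=\dim\mathcal H_p(\mathbb R^n)-1$ stays open along this path. Then $\mathbb R\oplus E_k$ remains isomorphic to $\mathcal H_p(\mathbb R^n)$ as a representation of the rotations in $\vartheta$. Let $\nu$ be the dimension of its invariant part.

At the end of the path, let $\lambda'$ be the lowest eigenvalue on functions $\chi e^{\mathrm ip\vartheta}$ with $\chi$ invariant. Let $\lambda''$ be the $(\nu+1)$-st eigenvalue on invariant functions, counting zero. The weight $p$ occurs in $\mathcal H_p(\mathbb R^n)$, so
$$\lambda'\le\lambda_k<\lambda_{k+1}\le\lambda''.\tag{3.1}$$
The invariant part $V$ of $\mathcal H_{p+1}(\mathbb R^n)$ has dimension greater than $\nu$. We contradict (3.1) in two ranges.

*Fixed $\epsilon$ and large $p$.* Since $F\le F(1)=1/\beta$, we have $\lambda'\ge\beta^2p^2$. The test space $\omega^{-1/2}V$ gives $\sqrt{\lambda''}\le p+C_\epsilon$. So (3.1) fails for all $p\ge p_0(\epsilon)$.

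*Fixed $p\ge l$ and $\epsilon\to0$.* At the end of the path, $\omega\to1/\beta$ boundedly on $\{y>0\}$. The test space $V$ gives $\limsup\lambda''\le(p+1)(p+m)$. Weak compactness in $H^1$ and Fatou's lemma give
$$\liminf\lambda'\ge\inf_\chi\frac{\int(|d\chi|^2+\beta^2p^2y^{-2}\chi^2)\,d\mu}{\int\chi^2\,d\mu}=\beta p(\beta p+m-1).$$
The equality holds because $y^{\beta p}$ is the positive ground state of this form. Since $\beta p>p+1$, (3.1) fails for small $\epsilon$.

So one path closes the gaps with $p\ge p_0$, and a second path closes the finitely many remaining ones. Take for $\mathcal U$ a small connected $C^2$-neighbourhood of their union. ∎

## 4. Transmission across a slow deformation

Fix $n,l,v$ as in Theorem 2. Put $a_\infty=v^{1/m}$, choose $b>a_\infty$ with $b^m<l/(l+1)$, and take $\mathcal U$ from Proposition 3.1.

By Proposition 2.3(a) and Baire's theorem, some $h_*\in\mathcal U$ has simple spectrum. Let $\phi_j$ be its orthonormal eigenfunctions, and define $\alpha_j>0$ by
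$$\alpha_j(\alpha_j+m-1)=\lambda_j(h_*)/a_\infty^2.$$
Weyl's law gives $\alpha_j\sim w_j$.

### 4.1. The metrics and the equation

For $h_t\in\mathcal U$ and a nonincreasing function $a(t)\in[a_\infty,1]$, set
$$g=e^{2A(t)}(dt^2+h_t),\qquad A(t)=\int_0^ta.$$
Since $\operatorname{tr}_h\dot h=0$, the Ricci tensor is given by
$$\begin{aligned}
\mathrm{Ric}_g(\partial_t,\partial_t)&=-m\dot a-\tfrac14|\dot h|^2,\\
\mathrm{Ric}_g(\partial_t,\cdot)|_{TS}&=\tfrac12\operatorname{div}_h\dot h,\\
\mathrm{Ric}_g|_{TS}&=\mathrm{Ric}_h-\big((m-1)a^2+\dot a\big)h-\tfrac12\ddot h+\tfrac12\dot hh^{-1}\dot h-\tfrac{m-1}2a\dot h.
\end{aligned}\tag{4.1}$$
A function is harmonic exactly when
$$\mathcal Lu:=u_{tt}+(m-1)a\,u_t+\Delta_{h_t}u=0.$$

Write $\|\cdot\|$ for the norm of $\mathcal E$. Call a solution on $(-\infty,T)\times S$ *regular* if $u(t)\in\mathcal E$ and $\|u(t)\|\to0$ as $t\to-\infty$. We have
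$$\frac d{dt}\Big(e^{(m-1)A}\frac d{dt}\|u\|^2\Big)=2e^{(m-1)A}\int\big(u_t^2+|du|^2_{h_t}\big)\,d\mu\ge0.$$
Hence **$\|u(t)\|$ is nondecreasing for every regular solution.**

On an interval where $(a,h)$ is constant, let $\Gamma$ be the positive operator on $\mathcal E$ with $\Gamma^2+(m-1)a\Gamma=-\Delta_h$. Put $\Gamma'=\Gamma+(m-1)a$. A solution splits as $u=u^++u^-$, where
$$\partial_tu^+=\Gamma u^+,\qquad\partial_tu^-=-\Gamma'u^-,\qquad u^+=(\Gamma+\Gamma')^{-1}(u_t+\Gamma'u).$$
We call $u^+$ the *growing part*. For a regular solution and $t_0<t$ in such an interval, monotonicity gives
$$\|u^-(t_0)\|\le\|u(t_0)\|+\|u^+(t_0)\|\le2\|u^+(t)\|+\|u^-(t)\|.$$
Consequently, with a fixed $c>0$,
$$\|u^-(t)\|\le4e^{-c(t-t_0)}\|u^+(t)\|\qquad\text{whenever }e^{-c(t-t_0)}\le\tfrac12.\tag{4.2}$$

Now suppose that $|\dot a|\le b^2$, and that the coefficients are constant near $-\infty$ and for $t\ge T-2$. On functions with mean zero on each slice,
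$$-\iint w\,\mathcal Lw=\iint\Big(w_t^2+|dw|^2_{h_t}+\tfrac{m-1}2\dot a\,w^2\Big).$$
This form is coercive, because $\lambda_1\ge mb^2$ by Lichnerowicz's theorem. So $\mathcal L:H^2\to L^2$ is invertible on such functions on $\mathbb R\times S$.

For $z\in\mathcal E$, take a cutoff $\chi$ rising from $0$ to $1$ on $[T-2,T-1]$, and define
$$Uz=\chi e^{(t-T)\Gamma}z-\mathcal L^{-1}\big([\mathcal L,\chi]e^{(t-T)\Gamma}z\big).\tag{4.3}$$
This is a regular solution on $t<T$ whose growing part near $T$ is $e^{(t-T)\Gamma}z$. By monotonicity it is the only one.

### 4.2. Passages

Put $a_i=a_\infty+1/i$. Fix smooth nondecreasing functions $\chi_1,\chi_2$ that equal $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac34,\infty)$, with $\chi_2'>0$ on the support of $\chi_1'$.

The *$i$-th passage along a path* $H:[0,1]\to\mathcal U$ is given by
$$h_t=H(\chi_1(t/i^3)),\qquad a(t)=a_{i-1}+(a_i-a_{i-1})\chi_2(t/i^3),\qquad0\le t\le i^3.$$
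Extend these coefficients by constants to all $t\in\mathbb R$. Let $U^0$ be the operator (4.3) with $T=i^3$, and define the *model transmission* by $G^0z=(U^0z)(0)$. For $t\le0$ we have $U^0z=e^{t\Gamma}G^0z$.

**Lemma 4.1.** For a compact smooth family of paths there is $C$ such that the following hold for all large $i$.

(a) The passage has $\mathrm{Ric}_g\ge0$. Also $\|\mathcal L^{-1}\|_{L^2\to H^2}\le C$ and $\|G^0\|\le C$.

(b) Suppose gap $k$ is open along all the paths. Then $\Pi_kG^0:E_k(H(1))\to E_k(H(0))$ has an inverse of norm at most $e^{Ci^3}$.

(c) In (b), if $H$ is a loop, this map has positive determinant if and only if $E_k$ is orientable along $H$.

*Proof.* (a) On the support of $\dot h$ we have $-\dot a\ge ci^{-5}$, while $\dot h$, $\nabla\dot h$ and $\ddot h$ are $O(i^{-3})$. In (4.1) the radial entry is thus at least $ci^{-5}$, the tangential block is at least $ch$, and the mixed entries are $O(i^{-3})$. Such a form is positive for large $i$. Off the support of $\dot h$, nonnegativity is immediate. The operator bounds follow from coercivity and elliptic estimates.

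(b) Define $\gamma(t)>0$ by
$$\gamma^2+(m-1)a\gamma=\nu(t):=\tfrac12(\lambda_k+\lambda_{k+1})(h_t),$$
and put $\Phi=\int_0^t\gamma$. The function $\gamma$ is Lipschitz with $\dot\gamma=O(i^{-3})$, and
$$e^{-\Phi}\mathcal Le^\Phi=\partial_t^2+(2\gamma+(m-1)a)\partial_t+\Delta_{h_t}+\nu+\dot\gamma.$$
Freeze the coefficients and drop $\dot\gamma$. On the $j$-th eigenfunction, the Fourier symbol in $t$ is
$$-\zeta^2+\mathrm i(2\gamma+(m-1)a)\zeta+\nu-\lambda_j.$$
Its modulus is at least $c(1+\zeta^2+\lambda_j)$, because $\nu$ stays away from the spectrum. So the frozen operators satisfy a uniform $H^2$ estimate.

Patch these estimates with a partition $\sum\psi_q(t)^2=1$ at scale $i$. The commutators and the variation of the coefficients contribute $O(1/i)$ times the $H^2$ norm, which is absorbed. Thus
$$\|e^{-\Phi}u\|_{H^2}\le C\|e^{-\Phi}\mathcal Lu\|_{L^2}\tag{4.4}$$
whenever the left side is finite.

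For $z\in E_k(H(1))$, the solution $U^0z$ extends to all $t$. Put
$$u=U^0z-\chi e^{t\Gamma}\Pi_kG^0z,$$
where $\chi=1$ for $t\le-1$ and $\chi=0$ for $t\ge0$. Near $-\infty$, $u$ contains only growing modes of index greater than $k$. Near $+\infty$, its growing modes have index at most $k$. So (4.4) applies, and its right side is at most $C\|\Pi_kG^0z\|$. Since $z=u^+(i^3)$ and $\Phi(i^3)\le Ci^3$, we get $\|z\|\le e^{Ci^3}\|\Pi_kG^0z\|$.

(c) For $0\le\sigma\le1$, replace $H(s)$ by $H(\sigma s)$ and $a_i-a_{i-1}$ by $\sigma(a_i-a_{i-1})$. The proof of (b) is uniform in $\sigma$. By (4.3), the resulting isomorphisms $E_k(H(\sigma))\to E_k(H(0))$ depend continuously on $\sigma$. At $\sigma=0$ the map is $e^{-i^3\Gamma}$, which has positive determinant. So the sign at $\sigma=1$ is the orientation holonomy of $E_k$. ∎

## 5. Harmonic functions with prescribed itineraries

### 5.1. The manifold

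For each pair $k_0\le k<N$, fix a family $H^\theta_{k,N}$ as in Proposition 2.3(b). Fix also a path in $\mathcal U$ from $h_\circ$ to $h_*$. From now on $E_k$ and $\Pi_k$ refer to $h_*$.

At stage $i$ we control $N_i$ modes, where $N_i\to\infty$ slowly. Constants $C,c>0$ at stage $i$ may depend on $N_i$ and on the fixed data, but on nothing else. A quantity is *moderate* if it is at most $e^{Ci^3}$, and *negligible* if it is at most $Ce^{-ci^6}$. Put $\epsilon_i=e^{-i^5}$.

At each stage we use finitely many inequalities, each of which holds once $i$ is large in terms of $N_i$. They are:

- the conclusions of Lemma 4.1;
- the bounds $|\dot h|,|\nabla\dot h|,|\ddot h|\le1$ and $C\le\sqrt i$;
- certain negligible quantities are less than $\epsilon_i$;
- certain moderate quantities times $\epsilon_{i-1}$ are small.

Choose a strictly increasing integer sequence $i_0(N)$, $N\ge0$, such that they all hold when $N_i=N$ and $i\ge i_0(N)$. Then put
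$$I=i_0(0),\qquad N_i=\max\{N:i_0(N)\le i\}\quad(i\ge I).$$
Thus $N_I=0$, $N_i-N_{i-1}\in\{0,1\}$, and $N_i\to\infty$.

An *itinerary* is a sequence $(\pi_i)_{i\ge I}$ of permutations of $\{1,2,\dots\}$ with $\pi_I=\mathrm{id}$, such that for each $i>I$ either $\pi_i=\pi_{i-1}$ or
$$\pi_i=(k_i\ \ k_i{+}1)\circ\pi_{i-1}\qquad\text{with }k_0\le k_i<N_{i-1}.$$
In the second case we call $i$ a *swap*. We think of $\pi_i(j)$ as the position in the spectrum occupied by the $j$-th harmonic function.

Given an itinerary and a parameter $\theta_i\in[0,1]$ for each swap, define a metric as follows.

1. For $t\le0$ take $a=1$ and $h=h_\circ$. This is a punctured Euclidean ball; add its centre $o$.
2. Keeping $h=h_\circ$, decrease $a$ to $a_{I-1}$ with $|\dot a|\le b^2$.
3. For $i=I,I+1,\dots$, insert the $i$-th passage on an interval $[s_i,s_i+i^3]$. Follow it by the $i$-th *rest* $[s_i+i^3,s_{i+1}]$, of length $i^6$, on which $(a,h)=(a_i,h_*)$.

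Passage $I$ follows the path from $h_\circ$ to $h_*$. A swap uses the loop $H^{\theta_i}_{k_i,N_{i-1}}$. All other passages use the constant loop.

By (4.1) and Lemma 4.1, the metric has $\mathrm{Ric}\ge0$. In terms of the distance $r$ from $o$ it is $dr^2+f^2h$, where $f=e^A$ and $df/dr=a\downarrow a_\infty$. The links have volume form $\mu$ and are bounded in $C^2$. So this is a $v$-metric, for all values of the parameters.

Let $t_i$ be the midpoint of rest $i$. Then $t_i\sim i^7/7$, and $\log r\sim a_\infty t$. Let $\Gamma_i$ be the operator $\Gamma$ on rest $i$. Its eigenvalues satisfy
$$\gamma_{i,p}=a_\infty\alpha_p+O(1/i),\qquad\gamma_{i,p+1}-\gamma_{i,p}\ge c\quad(p\le N_i+1).$$
Put $D_i=e^{-i^6\Gamma_i}$.

The mean of a harmonic function over a slice is constant in $t$. So the regular solutions on $\mathbb R\times S$ are exactly the harmonic functions vanishing at $o$. For such a function put $x_i=u^+(s_{i+1})$.

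For $i>I$, continue the coefficients by constants after passage $i$. Use (4.3) with $T=s_i+i^3$ to define the *transmission* $G_iz=(Uz)^+(s_i)$. It depends continuously, in operator norm, on the finitely many parameters involved. By uniqueness in (4.3), harmonic functions vanishing at $o$ correspond bijectively to sequences $(x_i)_{i\ge I}$ in $\mathcal E$ satisfying
$$x_{i-1}=G_iD_ix_i.\tag{5.1}$$

**Lemma 5.1.** Let $G_i^0$ be the model transmission of passage $i$. Then $\|G_i-G_i^0\|$ is negligible, uniformly in all earlier choices.

*Proof.* Translate so that $s_i=0$, and let $u=Uz$ and $x=G_iz$. By (4.2), $\|u^-(-2)\|\le Ce^{-ci^6}\|x\|$. Put $\hat u=u$ for $t\ge0$ and $\hat u=e^{t\Gamma_{i-1}}x+\chi u^-$ for $t\le0$, where $\chi=0$ for $t\le-1$ and $\chi=1$ near $0$.

The growing parts of $\hat u$ and $U^0z$ agree at the outer end, so $\hat u-U^0z$ extends to an element of $H^2(\mathbb R\times S)$. The model operator maps it to $[\mathcal L,\chi]u^-$, which has norm at most $Ce^{-ci^6}\|x\|$. Lemma 4.1(a) gives
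$$\|x-G_i^0z\|\le Ce^{-ci^6}\|x\|.$$
Since $\|G_i^0\|\le C$, the claim follows. ∎

### 5.2. Choosing the parameters

**Proposition 5.2.** For every itinerary, the parameters can be chosen so that there are harmonic functions $u_1,u_2,\dots$, vanishing at $o$, with the following properties.

(a) For $j\le N_i$, $u_j(t_i)$ is a nonzero multiple of a vector within $\epsilon_i$ of $\phi_{\pi_i(j)}$.

(b) For each fixed $j$,
$$\log\frac{\|u_j(t_i)\|}{\|u_j(t_{i-1})\|}=\frac{a_\infty i^6}2\big(\alpha_{\pi_i(j)}+\alpha_{\pi_{i-1}(j)}\big)+o(i^6).$$

(c) For every harmonic $u$ with $u(o)=0$ there are numbers $c_j$, independent of $i$, such that $\tilde u_i=u-\sum_{j\le N_i}c_ju_j$ satisfies
$$\|\Pi_{N_i}\tilde u_i^+(t_i)\|\le\epsilon_i\|\tilde u_i^+(t_i)\|\qquad\text{for all }i.$$

*Proof.* **Step 1: parameter intervals.** Let $\delta_q$ be the determinant of $\Pi_qG_i^0|_{E_q}$, with $\delta_0=1$. By Lemma 4.1, this block has moderate inverse for every $q\le N_{i-1}$, except for $q=k_i$ at a swap.

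At a swap write $k=k_i$. For $p\in\{k,k+1\}$, choose $z_p\in E_{k-1}$ with $\Pi_{k-1}G_i^0(\phi_p+z_p)=0$. Define the $2\times2$ Schur complement
$$K_{p'p}(\theta)=\langle G_i^0(\phi_p+z_p),\phi_{p'}\rangle,\qquad p,p'\in\{k,k+1\}.$$
Then $K_{kk}=\delta_k/\delta_{k-1}$ and $\det K=\delta_{k+1}/\delta_{k-1}$. So $K$ and $1/\det K$ are moderate, uniformly in $\theta$. By Lemma 4.1(b) and (c),
$$K_{kk}(0)>0>K_{kk}(1),$$
and both numbers have moderate reciprocals.

Choose $\eta>0$ with moderate reciprocal, smaller than the moduli of these two numbers, and such that $\eta|K_{k+1,k+1}|\le\frac12|\det K|$ for all $\theta$. There is a closed interval $\Theta_i\subset[0,1]$ on which $|K_{kk}|\le\eta$, with $K_{kk}=\eta$ at its left end and $K_{kk}=-\eta$ at its right end.

On $\Theta_i$ we have $|K_{k,k+1}K_{k+1,k}|\ge\frac12|\det K|$. Hence both off-diagonal entries have moderate reciprocals. From now on $\theta_i\in\Theta_i$.

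**Step 2: exact conditions for rapid growth.** We define maps $\Lambda_i:\mathcal E\to E_{N_i}$ with $\|\Lambda_i-\Pi_{N_i}\|\le\epsilon_i$. Start with $\Lambda_I=0$.

Given $\Lambda_{i-1}$, put $N=N_{i-1}$ and $B_i=\Lambda_{i-1}G_i|_{E_N}$. Gap $N$ is open in passage $i$, so $B_i$ has moderate inverse by Lemmas 4.1 and 5.1. Set
$$\Lambda_i=(D_i|_{E_N})^{-1}B_i^{-1}\Lambda_{i-1}G_iD_i+(\Pi_{N_i}-\Pi_N),\tag{5.2}$$
omitting the first term when $N=0$. That term is the identity on $E_N$. On $E_N^\perp$ its norm is at most a moderate multiple of $e^{-i^6(\gamma_{i,N+1}-\gamma_{i,N})}$, which is negligible. This completes the induction. The maps $\Lambda_i$ depend continuously on the parameters.

**Step 3: the equations.** For $j\le N_i$ and $p=\pi_i(j)$, we seek vectors
$$X_{ij}=X_{ij}^-+\phi_p+X_{ij}^+,\qquad Z_{ij}=Z_{ij}^-+\phi_p+Z_{ij}^+,$$
where $X^-_{ij},Z^-_{ij}\in E_{p-1}$ and $X^+_{ij},Z^+_{ij}\in E_p^\perp$. Up to scale, they will be the growing parts of $u_j$ at the outer and inner ends of rest $i$. So we want $Z_{ij}=e^{i^6\gamma_{i,p}}D_iX_{ij}$, that is,
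$$X_{ij}^-=e^{-i^6(\gamma_{i,p}-\Gamma_i)}Z_{ij}^-,\qquad Z_{ij}^+=e^{-i^6(\Gamma_i-\gamma_{i,p})}X_{ij}^+.\tag{5.3}$$

Regard all $\theta_i\in\Theta_i$, and all $X_{ij}^-,Z_{ij}^+$ of norm at most $\epsilon_i$, as given. We define the remaining components from passage $i$.

If $j=N_i>N_{i-1}$, then $p=j$. Determine $Z_{ij}^-\in E_{N_{i-1}}$ by
$$\Lambda_{i-1}G_iZ_{ij}=0.\tag{5.4}$$
By Step 2, the solution is unique and moderate.

If $j\le N_{i-1}$, put $p'=\pi_{i-1}(j)$ and $q=\min(p,p')$. We want
$$G_iZ_{ij}=\kappa_{ij}X_{i-1,j}.\tag{5.5}$$
Require $Z_{ij}^-\in E_{q-1}$, and impose the components of (5.5) in $E_{q-1}\oplus\mathbb R\phi_{p'}$:
$$\Pi_{q-1}G_iZ_{ij}=\kappa_{ij}\Pi_{q-1}X^-_{i-1,j},\qquad\langle G_iZ_{ij},\phi_{p'}\rangle=\kappa_{ij}.$$
This is a square linear system for $(Z_{ij}^-,\kappa_{ij})$.

Replace $G_i$ by $G_i^0$ and the given small vectors by zero. The system becomes block triangular. It has moderate inverse, because $q-1$ is never the swapped gap. Its solution has $\kappa=\delta_p/\delta_{p-1}$ if $p=p'$, and $\kappa=K_{p'p}$ otherwise. In both cases $1/\kappa$ is moderate, by Step 1.

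The actual system differs from this one by at most $C\epsilon_{i-1}$. So it is uniquely solvable, and $Z_{ij}^-$, $\kappa_{ij}$ and $1/\kappa_{ij}$ are moderate. The component of (5.5) in $E_{p'}^\perp$ now defines a moderate vector $X^+_{i-1,j}$.

All components of (5.5) have now been imposed, with one exception at each swap. For the label $j$ with $(p',p)=(k_i+1,k_i)$, there remains the defect
$$e_i=\langle G_iZ_{ij}-\kappa_{ij}X_{i-1,j},\phi_{k_i}\rangle.$$
It differs from $K_{k_ik_i}(\theta_i)$ by at most a moderate multiple of $\epsilon_{i-1}$, hence by less than $\eta$. Thus $e_i>0$ at the left end of $\Theta_i$ and $e_i<0$ at the right end, whatever the other data are.

**Step 4: a fixed point.** Map the given data to new data as follows. Replace $\theta_i$ by the point of $\Theta_i$ nearest to $\theta_i+e_i$. Replace $X_{ij}^-$ and $Z_{ij}^+$ by the right sides of (5.3). These are negligible, so they have norm at most $\epsilon_i$.

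This is a self-map of a closed convex subset of a countable product of Hilbert spaces. Each output coordinate depends continuously on finitely many input coordinates. The image is relatively compact, because the operators in (5.3) are compact. By the Schauder–Tychonoff theorem there is a fixed point.

The signs of $e_i$ exclude the endpoints of $\Theta_i$, so every $e_i$ vanishes at the fixed point. Hence (5.3), (5.4) and (5.5) all hold exactly.

**Step 5: proof of (a) and (b).** Let $i(j)$ be the first index with $N_i=j$. For $i\ge i(j)$ put $x_i=\sigma_{ij}X_{ij}$, where
$$\sigma_{i(j),j}=1,\qquad\sigma_{ij}=\sigma_{i-1,j}\,e^{i^6\gamma_{i,\pi_i(j)}}/\kappa_{ij}.$$
Define the earlier $x_i$ by (5.1). The whole sequence satisfies (5.1), so it defines a harmonic function $u_j$.

The vectors $Z_{ij}^-$ and $X_{ij}^+$ are moderate, and both are damped over half of the rest. So, with $p=\pi_i(j)$,
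$$u_j^+(t_i)=\sigma_{ij}e^{-i^6\gamma_{i,p}/2}(\phi_p+\text{negligible}).$$
By (4.2) the same holds for $u_j(t_i)$. This proves (a). It also shows that the logarithm in (b) equals
$$\tfrac12i^6\gamma_{i,\pi_i(j)}+\tfrac12(i-1)^6\gamma_{i-1,\pi_{i-1}(j)}-\log|\kappa_{ij}|+o(1).$$
This gives (b), with an error of at most $Ci^5\le i^{11/2}$.

**Step 6: proof of (c).** Let $W_i$ be the space of harmonic functions vanishing at $o$ for which $\Lambda_ix_i=0$. For $i=I$ this last condition is vacuous. By (5.1) and (5.2),
$$W_i=\{u\in W_{i-1}:(\Pi_{N_i}-\Pi_{N_{i-1}})x_i=0\}.$$
If $N_i=N_{i-1}$, then $W_i=W_{i-1}$. Otherwise (5.4) gives $W_{i-1}=W_i\oplus\mathbb Ru_{N_i}$. So the numbers $c_j$ can be chosen successively so that $\tilde u_i\in W_i$ for all $i$.

Let $z$ be the growing part of $\tilde u_i$ at the inner end of rest $i$, and let $N=N_{i-1}$. Since $\Lambda_{i-1}G_iz=0$, the norm $\|\Pi_Nz\|$ is at most a moderate multiple of $\|(1-\Pi_N)z\|$. After half of the rest this factor becomes negligible. If $N_i>N$, the $\phi_{N_i}$ component of the growing part vanishes throughout the rest. This proves (c). ∎

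## 6. Proof of Theorems 1 and 2

**Lemma 6.1.** Let $(d_j)$ be as in Theorem 2. There is an itinerary such that, for each $j$, the Cesàro means of $(\alpha_{\pi_i(j)})_i$ tend to $d_j$. Moreover, for every $J\ge k_0$ there are arbitrarily large $i$ for which $\pi_{i-1}=\pi_i$ sends all of $k_0,\dots,J$ to positions above $J$.

*Proof.* Labels $j<k_0$ never move, so we consider only $j\ge k_0$. Fix $J$ and put $y_j^J=\min(d_j,\alpha_J)$ for $k_0\le j\le J$. This sequence is nondecreasing, and by (1.2) its partial sums dominate those of $(\alpha_j)_{j\ge k_0}$.

We claim that $y^J$ lies in the closed convex hull of the vectors $(\alpha_{\sigma(j)})_{k_0\le j\le J}$, where $\sigma$ ranges over the finitely supported permutations of $\{k_0,k_0+1,\dots\}$. By separation, it suffices to show that
$$\inf_\sigma\sum c_j\alpha_{\sigma(j)}\le\sum c_jy^J_j\qquad\text{for every vector }c.$$
If some $c_j<0$, the infimum is $-\infty$. Otherwise let $c^*$ be the decreasing rearrangement of $c$. The rearrangement inequality and summation by parts give
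$$\sum c_jy^J_j\ge\sum c^*_jy^J_j\ge\sum c^*_j\alpha_j.$$
This proves the claim.

Hence there is a finite closed walk $\mathsf w_J$ from the identity, made of pauses and adjacent transpositions, along which the mean of $\alpha_{\pi(j)}$ is within $1/J$ of $y_j^J$ for $k_0\le j\le J$. To build it, visit the permutations in an approximating convex combination, and pause at each for a long time proportional to its weight. Include also one short pause at a permutation sending $k_0,\dots,J$ above $J$.

Wait at the identity until $N_{i-1}$ permits the transpositions in $\mathsf w_{k_0}$. Then, for $J=k_0,k_0+1,\dots$, run $\mathsf w_J$ and repeat it until:

- the running means are within $2/J$ of $y^J$;
- $N_{i-1}$ permits the transpositions in $\mathsf w_{J+1}$;
- the elapsed time is so long that part of one run of $\mathsf w_{J+1}$ changes these means by less than $1/J$.

While $\mathsf w_{J+1}$ is being repeated, the $j$-th running mean, for $j\le J$, stays within $3/J$ of the interval $[y_j^J,y_j^{J+1}]$. Since $y_j^J\to d_j$, the lemma follows. ∎

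Apply Proposition 5.2 to this itinerary.

**Degrees.** The mean value inequality, the monotonicity of $\|u(t)\|$, and $t_{i+1}/t_i\to1$ give
$$\deg u=\limsup_{i\to\infty}\frac{\log\|u(t_i)\|}{a_\infty t_i}.$$
If $d_j<\infty$, sum Proposition 5.2(b) over $i$. Summation by parts and $t_i\sim i^7/7$ give $\deg u_j=d_j$.

Conversely, if $\deg u_j<\infty$, the same sum bounds the means of $\alpha_{\pi_i(j)}$ over dyadic ranges of $i$. The Cesàro means are then bounded, so $d_j<\infty$. Hence $\deg u_j=d_j$ in all cases.

**There are no other functions of polynomial growth.** Let $u$ be harmonic with $u(o)=0$. By Proposition 5.2(a), (c) and by (4.2), the terms of its decomposition at $t_i$ are almost orthogonal. For large $i$,
$$\tfrac12\|u(t_i)\|^2\le\sum_{j\le N_i}c_j^2\|u_j(t_i)\|^2+\|\tilde u_i(t_i)\|^2\le2\|u(t_i)\|^2.\tag{6.1}$$
So $\deg u\ge d_j$ whenever $c_j\ne0$.

Suppose that $\deg u<\infty$. By (1.2), $d_j\to\infty$, so only finitely many $c_j$ are nonzero. The function $\tilde u=u-\sum c_ju_j$ therefore has finite degree, and it equals $\tilde u_i$ for large $i$. Proposition 5.2(c), (4.2) and monotonicity give
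$$\|\tilde u(t_{i+1})\|\ge\|\tilde u(s_{i+1})\|\ge\tfrac12\exp\big(\tfrac12i^6\gamma_{i,N_i+1}\big)\|\tilde u(t_i)\|.$$
Since $\gamma_{i,N_i+1}\to\infty$, finite degree forces $\tilde u=0$.

Thus $1$ and the $u_j$ with $d_j<\infty$ form a basis of the harmonic functions of polynomial growth. By (6.1), the degree of a combination is the largest degree occurring in it. Hence $d_j(M)=d_j$ for all $j$.

**Frequency.** Let $\varrho$ be the power $1/(2-n)$ of the Green function with pole $o$. The Colding–Minicozzi frequency of $u$ is
$$\frac12\frac{d\log I_u}{d\log s},\qquad\text{where }I_u(s)=s^{1-n}\int_{\varrho=s}u^2|\nabla\varrho|.$$
On our manifolds the Green function is a multiple of $\int_t^\infty e^{-(m-1)A}$. So $\log\varrho=A(t)+O(1)$, and $I_u$ is a constant multiple of $\int u(t)^2\,d\mu$. Bounded frequency would therefore imply
$$\log\frac{\|u(t_i)\|}{\|u(t_{i-1})\|}=O(i^6).$$
By Lemma 6.1, Proposition 5.2(b) and (6.1), this fails for every nonzero finite combination of the $u_j$ with $j\ge k_0$. It still fails after adding a constant. A function of infinite degree also has unbounded frequency. When $l=1$, these cases cover all nonconstant harmonic functions.

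This proves Theorem 2, and with it Theorem 1. ∎

## 7. The converse and the sharp constants

We use the following known facts about a manifold $M$ with $\mathrm{Ric}\ge0$ and $v>0$.

1. Its tangent cones at infinity are metric cones $C(X)$. Their links form a compact family of noncollapsed $\mathrm{RCD}(m-1,m)$ spaces of volume $v|S^m|$ [ChC, Ke, DG].
2. Along a blow-down, locally uniform limits of harmonic functions are harmonic. On a ball about the vertex of $C(X)$, a harmonic function expands as $\sum_{j\ge0}c_jr^{\alpha_j(X)}\varphi_j$. Here the $\varphi_j$ are the eigenfunctions of $X$, and $\alpha_j(X)(\alpha_j(X)+m-1)=\lambda_j(X)$. See [Hu, §§2–3].
3. Noncollapsed RCD spaces satisfy volume convergence, and balls of almost Euclidean volume are Gromov–Hausdorff close to Euclidean balls [DG]. Their heat kernels converge under pointed measured convergence [AHT], and satisfy $p_\tau(x,x)\le C/\mathrm{Vol}\,B_{\sqrt\tau}(x)$ for $\tau\le1$ [JLZ].

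*Proof of Theorem 3.* We first show, by a determinant argument in the style of [CM3, LW], that
$$\sum_{j=1}^kd_j(M)\ge\inf_X\sum_{j=1}^k\alpha_j(X).\tag{7.1}$$
We may assume $d_k(M)<\infty$. Given $\epsilon>0$, choose independent harmonic functions $1,u_1,\dots,u_k$ with $u_j\in\mathcal H_{d_j(M)+\epsilon}$. Put $\Sigma=\sum_{j\le k}(d_j(M)+\epsilon)$.

Let $Q(R)$ be their Gram matrix for the normalized volume measure on $B_R$. Hadamard's inequality gives $\det Q(R)=O(R^{2\Sigma})$. So there are radii $R_i\to\infty$ with
$$\det Q(2R_i)\le2^{2\Sigma+2\epsilon}\det Q(R_i).$$

Take bases of the span that are orthonormal on $B_{2R_i}$, and rescale distances by $1/R_i$. By the mean value and gradient estimates, a subsequence converges locally uniformly to harmonic functions on $B_2\subset C(X)$. Their Gram matrix on $B_2$ is at most the identity. Their Gram determinant on $B_1$ is at least $2^{-2\Sigma-2\epsilon}$.

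By fact 2, restriction of harmonic functions from $B_2$ to $B_1$ has singular values $2^{-\alpha_j(X)}$, $j\ge0$. So that determinant is at most $\prod_{j\le k}2^{-2\alpha_j(X)}$. Letting $\epsilon\to0$ proves (7.1).

It remains to show that $\alpha_j(X)/w_j\to1$ uniformly in $X$. Let $X_i\to X$ be links and let $\tau_i\to0$. Suppose that $x_i\to x$, where $x$ has volume density one, as almost every point does.

By volume convergence and the Bishop–Gromov inequality, the balls $B_{R\sqrt{\tau_i}}(x_i)$ have asymptotically Euclidean volume for each fixed $R$. So the rescaled pointed spaces converge to $\mathbb R^m$, and
$$(4\pi\tau_i)^{m/2}p^{X_i}_{\tau_i}(x_i,x_i)\to1.$$
These functions of $x_i$ are uniformly bounded by fact 3, and the volume measures converge. Integrating gives
$$(4\pi\tau_i)^{m/2}\sum_je^{-\tau_i\lambda_j(X_i)}\to v|S^m|.$$

The same holds with $s\tau_i$ in place of $\tau_i$, for every $s>0$. The continuity theorem for Laplace transforms now gives
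$$\tau_i^{m/2}\,\#\{j:\lambda_j(X_i)\le1/\tau_i\}\to\frac{\omega_m\,v|S^m|}{(2\pi)^m}=\frac{2v}{m!}.$$
The family of links is compact, so Weyl's law is uniform over it. Together with (7.1), this proves the theorem. ∎

*Proof of Corollary 4.* (a) Choose $l$ with $v<l/(l+1)$, and apply Theorem 2 with $d_j=\alpha_j$.

(b) Theorem 3 gives
$$d_k(M)\ge\frac1k\sum_{j\le k}d_j(M)\ge\Big(\frac mn-o(1)\Big)w_k.$$
Since $\dim\mathcal H_d(\mathbb R^n)\sim2d^m/m!$, this is the stated upper bound.

For equality, choose integers $k_0-1=q_0<q_1<\cdots$ with $q_{s-1}/q_s\to0$. On the block $q_{s-1}<j\le q_s$, let $d_j$ be the mean $\bar\alpha_s$ of the $\alpha_j$ in that block. Then (1.2) holds, and $\bar\alpha_s\sim\frac mnw_{q_s}$.

For the metric given by Theorem 2, we have $\dim\mathcal H_d\ge q_s$ at the first integer $d$ above $\bar\alpha_s$. At the last integer below $\bar\alpha_s$, we have $\dim\mathcal H_d\le q_{s-1}+1$. This gives the stated upper and lower limits.

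Finally, for $c\in[0,1]$, the choice $d_j=c^{-1/m}\alpha_j$ for $j\ge k_0$ gives the limit $cv$. When $c=0$ this means $d_j=\infty$.

(c) Put $D=2k+2$. By (1.1),
$$\dim\mathcal P_{2k}(M)\le\frac12\int_0^D\dim\mathcal H_s(M)\,ds=\frac D2+\frac12\max_q\sum_{j\le q}\big(D-d_j(M)\big).$$
By Theorem 3, for each $\epsilon\in(0,1)$ the maximum is at most
$$C_\epsilon+\sum_j\big(D-(1-\epsilon)w_j\big)_+\le C_\epsilon+(1-\epsilon)^{-m}\,\frac{2vD^n}{n!}.$$
Thus $\dim\mathcal P_d(M)\le(v+o(1))\,d^n/n!$. By [CM4], $\dim\mathcal P_d(\mathbb R^n)\sim d^n/n!$, which completes the proof. ∎
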